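\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\At}{\widetilde{\mathbb{A}}}
\newcommand{\Modd}{\operatorname{Mod}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title{Non-flat surface bundles over $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $g\ge3$ we construct a bundle of closed oriented surfaces of genus $g$ over a closed $3$-manifold that admits no flat connection. The obstruction comes from a fixed point theorem for twist maps of the annulus, together with a Milnor--Wood inequality.
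\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed orientable surface of genus $g\ge2$. A smooth $\Sigma_g$-bundle $E\to B$ is \emph{flat} if $E$ carries a foliation complementary to the fibers. The holonomy of such a foliation is an action of $\pi_1(B)$ on $\Sigma_g$ by diffeomorphisms, and it lifts the monodromy of the bundle. Deciding whether a bundle is flat is thus a form of the Nielsen realization problem.

The first non-flat surface bundles are due to Morita \cite{mor}. They are detected by Bott's vanishing theorem, and their bases have dimension $6$. It was later shown that the mapping class group $\Modd(\Sigma_g)$ cannot be realized by $C^1$ diffeomorphisms if $g\ge3$ (Franks--Handel \cite{fh2}), and in fact not even by homeomorphisms (Markovic \cite{mar} for $g\ge6$; see Chen \cite{chen} for all $g\ge2$). Every finitely presented group is the fundamental group of a closed $4$-manifold, so these theorems give non-flat bundles over bases of dimension $4$.

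They give no information in dimensions $2$ and $3$, where fundamental groups are much more restricted. Kotschick and Morita \cite{km} proved that a surface bundle over a surface becomes flat after a fiber sum with a trivial bundle. In the opposite direction, Bestvina, Church and Souto \cite{bcs} used Milnor's inequality to rule out flat connections with an additional property, such as having a prescribed section as a leaf, or being invariant under a prescribed finite group. Whether all surface bundles over surfaces, or over $3$-manifolds, are flat is a long-standing problem; see Mann--Tshishiku \cite{mt} for a survey of this circle of questions. To our knowledge, no non-flat bundle with closed surface fibers was known over a base of dimension less than $4$.

In this paper we answer the question for $3$-manifolds. Denote by $N_g$ the connected sum of $g$ projective planes.

\begin{theorem*}[see Theorem \ref{thm:main}]
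The following bundles exist:
\begin{enumerate}
\item for every $g\ge3$, a non-flat oriented $\Sigma_g$-bundle over $N_g\times S^1$;
\item for every even $g\ge4$, a non-flat $\Sigma_g$-bundle over a closed orientable Seifert manifold.
\end{enumerate}
In both cases, the monodromy cannot be realized by $C^1$ diffeomorphisms.
\end{theorem*}

The bundle in (1) is easy to describe. A point of $N_g$ determines a pair of points on the orientation cover $\Sigma_{g-1}$. We attach a handle at these two points, and the coordinate in $S^1$ is the angle by which its two ends are glued.

The base in (1) is not orientable, and the monodromy in (2) does not preserve the orientation of the fiber. Our argument needs one of these two features, so it does not decide the case of oriented bundles over oriented $3$-manifolds. It also leaves open the case where the base is a surface. One dimension higher, the restriction on orientations disappears.

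\begin{corollary*}[see Corollary \ref{cor:dim}]
For all $g\ge3$ and $d\ge4$, there is a non-flat oriented $\Sigma_g$-bundle over a closed, oriented, aspherical $d$-manifold.
\end{corollary*}

The monodromy of our bundles preserves a curve $\gamma$, and it sends the fiber of the Seifert fibration of the base to the Dehn twist along $\gamma$. A realization would therefore act on the annular cover associated to $\gamma$. In Section \ref{sec:setup} we define the bundles and state a theorem on the annulus that excludes such an action. In Section \ref{sec:fix} we show that a twist map with a suitable symmetry has a point of period $2$ that travels once around the annulus. In Section \ref{sec:compl} we show that such a point forces a bound on the Euler class of the centralizer. In Section \ref{sec:closed} we check that our bundles violate this bound.

The proof draws on several known ideas. The fixed point argument uses the index from Birkhoff's proof of the Poincar\'e--Birkhoff theorem \cite{bir,bn}, with the symmetry replacing the preservation of area. The bound is the inequality of Milnor \cite{mil} and Wood \cite{wood}. As in \cite{bcs}, it is violated by a point-pushing construction, but here we have no global fixed point at which to differentiate. We act instead on ordered sets attached to the complement of an invariant compact set, in the spirit of Calegari \cite{cal}. Differentiability is used only to straighten a diffeomorphism near its fixed points, as was done by Handel \cite{han} and Franks--Handel \cite{fh1}.

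\section{Surface bundles and twist maps}
\label{sec:setup}

This section contains the two families of examples, and the statement about the annulus to which the main theorem will be reduced. We write $[a,b]:=aba^{-1}b^{-1}$.

\subsection{Realizations}

The monodromy of a $\Sigma_g$-bundle $E\to B$ is a homomorphism $\rho$ from $\pi_1(B)$ to the group of isotopy classes of homeomorphisms of $\Sigma_g$. The bundle is \emph{oriented} if its fibers are coherently oriented; in this case $\rho$ takes values in $\Modd(\Sigma_g)$.

\begin{definition}
A \emph{realization} of $\rho$ is a homomorphism $\Phi\colon\pi_1(B)\to\operatorname{Homeo}(\Sigma_g)$ such that $\Phi(u)$ lies in the isotopy class $\rho(u)$ for all $u\in\pi_1(B)$.
\end{definition}

The holonomy of a flat connection is a realization by diffeomorphisms.

\subsection{The examples}

Fix $h\ge2$ and a hyperbolic metric on $N:=N_{h+1}$. Let $S\cong\Sigma_h$ be the orientation cover of $N$, and let $\sigma\colon S\to S$ be the deck involution. It is an orientation-reversing isometry without fixed points. We denote by $UT_xS$ the circle of unit tangent vectors at $x\in S$, and by $R_\theta$ the rotation of tangent vectors by the angle $\theta\in S^1=\R/2\pi\Z$. Notice that $d\sigma\circ R_\theta=R_{-\theta}\circ d\sigma$.

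To \emph{blow up} a point $x\in S$ means to replace it with the boundary circle $UT_xS$. Geodesic polar coordinates give collars for these circles, so the gluings below produce smooth bundles.

\begin{example}
\label{ex:one}
Given $(x,\theta)\in S\times S^1$, blow up both $x$ and $\sigma(x)$, and glue the two boundary circles by
\[
d\sigma\circ R_\theta\colon UT_xS\longrightarrow UT_{\sigma(x)}S.
\]
This map reverses the orientation, so the result is a closed oriented surface $F_{x,\theta}$ of genus $h+1$. The inverse of the gluing map is $R_{-\theta}\circ d\sigma=d\sigma\circ R_\theta$. Hence $F_{x,\theta}$ and $F_{\sigma(x),\theta}$ are the same oriented surface, and we obtain an oriented $\Sigma_{h+1}$-bundle
\[
E_1\longrightarrow B_1:=N\times S^1.
\]
\end{example}

\begin{example}
\label{ex:two}
Given $(x,\theta)\in S\times S^1$, take two copies of $S$, blow up $x$ in each of them, and glue the first boundary circle to the second by $R_\theta$. Orient the resulting surface $F'_{x,\theta}$, of genus $2h$, as the first copy of $S$. Applying $\sigma$ to both copies gives an orientation-reversing diffeomorphism $F'_{x,\theta}\to F'_{\sigma(x),-\theta}$. The quotient by this involution is a $\Sigma_{2h}$-bundle
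\[
E_2\longrightarrow B_2:=(S\times S^1)\big/\big((x,\theta)\sim(\sigma(x),-\theta)\big).
\]
The base $B_2$ is orientable, and it is a circle bundle over $N$.
\end{example}

Both bases are doubly covered by $S\times S^1$, so $\pi_1(S)\times\Z$ is a subgroup of index $2$ of $\pi_1(B_i)$. Let $c$ be a generator of the factor $\Z$. In each fiber, the glued circle is an essential simple closed curve, which we call $\gamma$.

\begin{lemma}
\label{lem:mon}
For $i=1,2$, the monodromy $\rho$ of $E_i$ preserves the isotopy class of $\gamma$. Moreover:
\begin{enumerate}
\item $\rho(c)$ is the Dehn twist along $\gamma$ or its inverse;
\item over $S\times\{0\}$ the fibers are coherently oriented, and the curves $\gamma$ form a subbundle isomorphic to the unit tangent bundle $UTS$;
\item let $u\in\pi_1(B_i)$ lie outside $\pi_1(S)\times\Z$. If $i=1$, then $ucu^{-1}=c$, and $\rho(u)$ preserves the orientation and exchanges the sides of $\gamma$. If $i=2$, then $ucu^{-1}=c^{-1}$, and $\rho(u)$ reverses the orientation and preserves the sides of $\gamma$.
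\end{enumerate}
\end{lemma}

\begin{proof}
The curves $\gamma$ form a subbundle of $E_i$. Along $c$, the complement of $\gamma$ does not change and the gluing map makes one full turn; this gives (1). Statement (2) holds by construction. A loop representing $u$ lifts to a path from $(x,0)$ to $(\sigma(x),0)$. In Example \ref{ex:one}, this path carries the side of $\gamma$ around $x$ to the side around $\sigma(x)$. In Example \ref{ex:two}, each copy of $S$ returns to itself with its orientation reversed, and the circle factor is reflected. This gives (3).
\end{proof}

\subsection{Twist maps}

Let $\A:=(\R/\Z)\times[0,1]$, with boundary circles $C_j:=(\R/\Z)\times\{j\}$ for $j=0,1$. Its universal cover is the strip $\At=\R\times[0,1]$, with boundary lines $L_0$, $L_1$ and deck transformation $\tau(x,y):=(x+1,y)$.

\begin{definition}
\label{def:twist}
A \emph{unit twist} is an orientation-preserving homeomorphism $z$ of $\A$ which preserves $C_0$ and $C_1$, and has a lift $Z$ to $\At$ such that $Z$ has a fixed point on $L_0$ and $Z\tau^{-1}$ has a fixed point on $L_1$. We say that $z$ is \emph{symmetric} if there is a homeomorphism $s$ of $\A$ of one of the following kinds:
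\begin{enumerate}[label=(S\arabic*)]
\item\label{s1} $s$ preserves the orientation, exchanges $C_0$ and $C_1$, and $szs^{-1}=z$;
\item\label{s2} $s$ reverses the orientation, preserves $C_0$ and $C_1$, and $szs^{-1}=z^{-1}$.
\end{enumerate}
\end{definition}

Consider the orientation-preserving homeomorphisms of $\A$ that preserve each $C_j$ and commute with $z$, and let $G(z)$ be the group of all their lifts to $\At$. The next two sections are devoted to the following result.

\begin{theorem}
\label{thm:ann}
Let $z$ be a symmetric unit twist which is a $C^1$ diffeomorphism on the interior of $\A$. If $e\ge h\ge1$, then $\tau^e$ is not a product of $h$ commutators in $G(z)$.
\end{theorem}

Throughout the proof we work with the following lift of $z^2$:
\[
W:=Z^2\tau^{-1}.
\]

\begin{lemma}
\label{lem:w}
Let $z$ be a unit twist.
\begin{enumerate}
\item The map $W$ moves each point of $L_0$ to the left and each point of $L_1$ to the right.
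\item The elements $\tau$, $Z$ and $W$ are central in $G(z)$.
\item If $\tilde s$ is a lift of a homeomorphism $s$ as in Definition \ref{def:twist}, then $\tilde sW\tilde s^{-1}$ equals $W$ in case \ref{s1} and $W^{-1}$ in case \ref{s2}.
\end{enumerate}
\end{lemma}

\begin{proof}
An increasing homeomorphism of $\R$ that commutes with the unit translation and has a fixed point moves every point by less than $1$. Applying this to $Z^2$ on $L_0$ and to $(Z\tau^{-1})^2$ on $L_1$, we get (1). It also follows that $Z$ is the only lift of $z$ with a fixed point on $L_0$, and that $Z\tau^{-1}$ is the only one with a fixed point on $L_1$.

The elements of $G(z)$ commute with $\tau$, as they cover maps that act trivially on $\pi_1(\A)$. If $a\in G(z)$, then $aZa^{-1}$ is a lift of $z$ with a fixed point on $L_0$, so it equals $Z$. This proves (2).

For (3), we have $\tilde s\tau\tilde s^{-1}=\tau^{-1}$ in both cases. In case \ref{s1}, the map $\tilde sZ\tilde s^{-1}$ is a lift of $z$ with a fixed point on $L_1$. Thus it is $Z\tau^{-1}$, and $\tilde sW\tilde s^{-1}=Z^2\tau^{-2}\tau=W$. In case \ref{s2}, it is a lift of $z^{-1}$ with a fixed point on $L_0$. Thus it is $Z^{-1}$, and $\tilde sW\tilde s^{-1}=Z^{-2}\tau=W^{-1}$.
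\end{proof}

\section{A fixed point theorem}
\label{sec:fix}

A general unit twist may push the whole interior of $\A$ from one boundary circle towards the other, and then $W$ has no fixed points. We now show that a symmetry prevents this. No differentiability is needed here.

\begin{proposition}
\label{prop:fix}
If $z$ is a symmetric unit twist, then $W$ has a fixed point.
\end{proposition}

\begin{proof}
Call a pair $(p,q)$ of paths $[0,1]\to\At$ a \emph{crossing} if $p(t)\ne q(t)$ for all $t$, both paths start on the same boundary line, and both end on the other one. Let $\Theta(p,q)$ be the net change of the argument of the vector $q(t)-p(t)$. This vector is horizontal for $t=0,1$. Hence $\Theta(p,q)\in\pi\Z$, and it does not change under homotopies through crossings. Moreover, $\Theta(q,p)=\Theta(p,q)$.

A homeomorphism $s$ of type \ref{s1} is isotopic to $(x,y)\mapsto(-x,1-y)$, and one of type \ref{s2} is isotopic to $(x,y)\mapsto(-x,y)$. Here isotopies may move points along the boundary. Lifting them, we obtain
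\begin{equation}
\label{eq:theta}
\Theta(\tilde sp,\tilde sq)=\begin{cases}
\Theta(p,q)&\text{in case \ref{s1}},\\
-\Theta(p,q)&\text{in case \ref{s2}}.
\end{cases}
\end{equation}

Suppose that $W$ has no fixed points, and let $p$ be a path from $L_0$ to $L_1$. Then $(p,Wp)$ is a crossing. Any two paths from $L_0$ to $L_1$ are homotopic through such paths, so $I:=\Theta(p,Wp)$ does not depend on $p$. By Lemma \ref{lem:w}(1), $I$ is an odd multiple of $\pi$.

In case \ref{s1}, the path $\tilde sp$ goes from $L_1$ to $L_0$. By \eqref{eq:theta} and Lemma \ref{lem:w}(3),
\[
I=\Theta(\tilde sp,\tilde sWp)=\Theta(\tilde sp,W\tilde sp)=-I.
\]
In case \ref{s2}, the path $p':=\tilde sWp=W^{-1}\tilde sp$ goes from $L_0$ to $L_1$, and
\[
-I=\Theta(\tilde sp,\tilde sWp)=\Theta(Wp',p')=I.
\]
Either way $I=0$, a contradiction.
\end{proof}

\section{The complement of the fixed set}
\label{sec:compl}

In view of Proposition \ref{prop:fix}, Theorem \ref{thm:ann} follows from the next statement, which does not involve the symmetry.

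\begin{proposition}
\label{prop:bound}
Let $z$ be a unit twist which is a $C^1$ diffeomorphism on the interior of $\A$, and assume that $W$ has a fixed point. If $e\ge h\ge1$, then $\tau^e$ is not a product of $h$ commutators in $G(z)$.
\end{proposition}

We argue by contradiction. For the rest of this section, $z$ is as in the statement, $G:=G(z)$, and we assume that
\begin{equation}
\label{eq:rel}
\tau^e=[a_1,b_1]\cdots[a_h,b_h],\qquad a_i,b_i\in G,\quad e\ge h\ge1.
\end{equation}

Set $\widetilde P:=\Fix(W)$. By Lemma \ref{lem:w}, this set is $G$-invariant and misses the boundary. It is therefore the preimage of a nonempty compact set $P$ in the interior of $\A$. The map $f:=z^2$ fixes $P$ pointwise.

Let $U$ be the component of $\A\setminus(P\cup C_1)$ that contains $C_0$. It is a noncompact planar surface with boundary $C_0$, and its preimage $\widetilde U\subset\At$ is connected. The group $G$ acts on both $U$ and $\widetilde U$. Finally, set $K:=\A\setminus U$. After two preliminary steps, we treat separately the cases where $K$ is connected and disconnected.

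\subsection{Ordered sets}

We say that an order-preserving action of $G$ on a totally ordered set $\Omega$ is \emph{cofinal} if, for every $x\in\Omega$, the sequence $(\tau^nx)_{n\in\Z}$ is strictly increasing and has no upper or lower bound in $\Omega$. The following lemma is a form of the Milnor--Wood inequality \cite{mil,wood}.

\begin{lemma}
\label{lem:mw}
In a cofinal action of $G$, no positive power of $W$ has a fixed point.
\end{lemma}

\begin{proof}
A periodic point of an order-preserving bijection is fixed. So suppose that the set $\Omega_0$ of fixed points of $W$ is nonempty. It is $G$-invariant, since $W$ is central, and $Z^2=\tau$ on $\Omega_0$. Hence every $Z$-orbit in $\Omega_0$ is strictly increasing and unbounded in both directions.

We claim that $[a,b]x<Z^2x$ for all $a,b\in G$ and $x\in\Omega_0$. Writing $x=bay$, this becomes
\[
aby<Z^2bay.
\]
For fixed $y$, this inequality is unaffected if we multiply $a$ or $b$ by a power of the central element $Z$. We may therefore assume that $y\le ay<Zy$ and $y\le by<Zy$. Then
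\[
aby<aZy=Zay<Z^2y\le Z^2by\le Z^2bay,
\]
which proves the claim.

Applying the claim $h$ times to \eqref{eq:rel}, we get $\tau^ex<Z^{2h}x=\tau^hx$ for $x\in\Omega_0$. This contradicts $e\ge h$.
\end{proof}

\subsection{Straightening near the fixed set}

The next lemma is the only point where we use derivatives. The argument goes back to Handel \cite{han}; see also \cite{fh1}.

The strip is convex and $W$ commutes with $\tau$. Hence, for $t\in[0,1]$, the map $(1-t)\id+tW$ covers a self-map $f_t$ of the interior of $\A$. We have $f_0=\id$ and $f_1=f$, and each $f_t$ fixes $P$ pointwise. Let $P'\subseteq P$ be the set of accumulation points of $P$.

\begin{lemma}
\label{lem:str}
The following statements hold.
\begin{enumerate}
\item There is a neighborhood $V$ of $P'$ such that $f_t(V\setminus P)\cap P=\emptyset$ for all $t\in[0,1]$.
\item There is an isotopy of $\A$, fixing $P$ pointwise, from $f$ to a homeomorphism $f'$ which is the identity on a neighborhood of $P\cup C_1$.
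\end{enumerate}
\end{lemma}

\begin{proof}
At a point of $P'$, the derivative of $f$ fixes a nonzero vector, namely any limit of unit vectors pointing to nearby points of $P$. Since $f$ preserves the orientation, its eigenvalues there are $1$ and some $\lambda>0$. The derivative of $f_t$ has eigenvalues $1$ and $1-t+t\lambda$, so it is invertible.

Thus the $C^1$ map $F(x,t):=(f_t(x),t)$ is a local diffeomorphism along the compact set $P'\times[0,1]$, on which it is injective. It follows that $F$ is an open embedding of $V_0\times[0,1]$ in $\A\times[0,1]$, for some open neighborhood $V_0$ of $P'$ in the interior of $\A$. Choose an open neighborhood $V\subseteq V_0$ of $P'$ with $f_t(V)\subseteq V_0$ for all $t$. If $x\in V$ and $q:=f_t(x)$ lies in $P$, then $q\in V_0$ and $f_t(q)=q=f_t(x)$, so $x=q$. This proves (1).

On $F(V\times[0,1])$, consider the time-dependent vector field $(\partial_tf_t)\circ f_t^{-1}$. It is of class $C^1$, because $\partial_tf_t=W-\id$ in the coordinates of the strip. By (1), it vanishes at the points of $P$. Let $V_1$ be an open neighborhood of $P'$ with compact closure in $V$. Multiply the vector field by a smooth function which is compactly supported in $F(V\times[0,1])$ and equals $1$ on $F(V_1\times[0,1])$. The resulting flow $\varphi_t$ fixes $P$ pointwise and agrees with $f_t$ on $V_1$. Therefore $\varphi_t^{-1}\circ f$ is an isotopy, relative to $P$, from $f$ to a map which is the identity on $V_1$.

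The set $P\setminus V_1$ consists of finitely many isolated points of $P$. Since our map preserves the orientation, a further isotopy, supported in small disks around these points and in a thin collar of $C_1$, makes it the identity near them and near $C_1$. This proves (2).
\end{proof}

\subsection{The connected case}

We recall some facts from Carath\'eodory's theory of prime ends \cite[Chapter 2]{pom}. Let $D$ be a bounded simply connected domain in the plane. Identify it with the open unit disk by a Riemann map, and let $D^*$ be the corresponding closed disk. Then:
\begin{enumerate}[label=(C\arabic*)]
\item\label{c1} every homeomorphism of $\overline D$ that preserves $D$ induces a homeomorphism of $D^*$;
\item\label{c2} a path in $D$ that converges to a point of $\partial D$ also converges in $D^*$;
\item\label{c3} if the Euclidean diameters of a sequence of arcs in $D$ tend to zero, then so do their diameters in $D^*$.
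\end{enumerate}

\begin{lemma}
\label{lem:conn}
The set $K$ is not connected.
\end{lemma}

\begin{proof}
Assume that it is. View $\A$ as a round annulus in the plane with inner boundary $C_0$, and let $D$ be the union of $U$ and the disk bounded by $C_0$. The complement of $D$ in the sphere is connected, so $D$ is simply connected. Adding the circle $\partial D^*$ to $U$ we get a closed annulus $U^*$, on which $G$ acts by \ref{c1}. Its universal cover is $\widetilde U\cup\Omega$, where $\Omega$ is a line, and the action of $G$ on $\widetilde U$ extends to it. Since $\tau$ generates the deck group, the action on $\Omega$ is cofinal.

Choose a point $p\in P$ whose second coordinate is minimal. Let $r\colon[0,1]\to\A$ be the vertical segment from $C_0$ to $p$, so that $r(v)\in U$ for $v<1$. If $p$ were isolated in $P$, a punctured neighborhood of $p$ would lie in $U$. Then $p$ would be isolated in $K$, which is impossible, as $K$ is connected and contains $C_1$. Thus $p\in P'$.

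By Lemma \ref{lem:str}(1), if $v<1$ is close to $1$, the segment $J_v:=\{f_t(r(v)):t\in[0,1]\}$ misses $P$, and hence lies in $U$. Its diameter tends to zero as $v\to1$. By \ref{c3}, the same holds for its diameter in $U^*$.

Let $\tilde r$ be a lift of $r$. By \ref{c2}, $\tilde r(v)$ converges to some $\xi\in\Omega$ as $v\to1$. The lift of $J_v$ that starts at $\tilde r(v)$ ends at $W\tilde r(v)$, by the definition of $f_t$. So $W\tilde r(v)$ also converges to $\xi$, and $W\xi=\xi$. This contradicts Lemma \ref{lem:mw}.
\end{proof}

\subsection{The disconnected case}

By Lemma \ref{lem:conn}, the surface $U$ has at least two ends, so $\pi_1(U)$ is a nonabelian free group. Give $U$ a complete hyperbolic metric with geodesic boundary, for example by uniformizing its double.

Let $\widehat U\to\widetilde U\to U$ be the universal cover, and fix a boundary line $L$ of $\widehat U$. It projects homeomorphically onto $L_0$. Each element of $G$ has a unique lift to $\widehat U$ that preserves $L$, and this defines an action of $G$ on $\widehat U$. The element $\tau$ acts as the deck transformation $\delta\in\pi_1(U)$ that generates the stabilizer of $L$.

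Let $\Omega$ now be the set of boundary lines of $\widehat U$ other than $L$. Their orthogonal projections to $L$ are disjoint bounded intervals, and we order $\Omega$ accordingly. Equivalently, $L'<L''$ if there are disjoint properly embedded arcs joining points $x'<x''$ of $L$ to $L'$ and $L''$ respectively. By the second description, $G$ preserves the order. By the first, the action is cofinal.

We call a subsurface of $U$ \emph{essential} if it is compact, connected and $\pi_1$-injective, contains $C_0$, and has negative Euler characteristic. Every compact subset of $U$ lies in an essential subsurface. In what follows, isotopies are not required to fix the boundary pointwise.

We use the Nielsen--Thurston classification in the following form (see \cite{blm} and \cite[Chapter 13]{primer}). An orientation-preserving homeomorphism of a compact surface of negative Euler characteristic determines a canonical decomposition of the surface into \emph{pieces} of negative Euler characteristic. Up to isotopy, this decomposition depends only on the isotopy class of the homeomorphism. After an isotopy, some positive power preserves every piece, and its restriction to each piece is isotopic either to the identity or to a pseudo-Anosov map. Conversely, a $\pi_1$-injective subsurface which is preserved by some power, and on which that power is pseudo-Anosov, is a piece.

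The isotopy of Lemma \ref{lem:str}(2) preserves $U$, and the restriction of $f'$ to $U$ has compact support. Choose an essential subsurface $Y_0$ containing this support. Then $f'$ preserves $Y_0$. Let $Y\subseteq Y_0$ be the piece of $f'|_{Y_0}$ that contains $C_0$.

\begin{lemma}
\label{lem:per}
The piece $Y$ is pseudo-Anosov.
\end{lemma}

\begin{proof}
Assume that it is not. As $\chi(Y)<0$, there is a properly embedded arc $\alpha\subset Y$, with both endpoints on $C_0$, which cannot be homotoped into $C_0$ relative to its endpoints. This remains true in $U$, because $Y$ is $\pi_1$-injective. For some $n\ge1$, the oriented arcs $f^n(\alpha)$ and $\alpha$ are homotopic in $U$ through paths with endpoints on $C_0$.

Choose a lift $\widehat\alpha\subset\widehat U$ that starts on $L$. It ends on some $L'\in\Omega$. The lifts of $\alpha$ that start on $L$ are the arcs $\tau^k\widehat\alpha$, so $W^nL'=\tau^kL'$ for some $k\in\Z$. We will show that $k=0$, which contradicts Lemma \ref{lem:mw}.

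Set $T:=\tau^{-k}W^n$, and let $\widetilde\alpha\subset\widetilde U$ be the projection of $\widehat\alpha$. Since $T$ preserves $L$ and $L'$, the arcs $T\widetilde\alpha$ and $\widetilde\alpha$ are homotopic in $\At\setminus\widetilde P$ through paths with endpoints on $L_0$. Given such a path $\beta$, close it up by a segment of $L_0$, and let $Q(\beta)$ be the set of points of $\widetilde P$ around which the resulting loop has nonzero winding number. This set is bounded and is not changed by homotopies as above. Moreover, $Q(T\beta)=T(Q(\beta))$. Hence $T$ preserves $Q(\widetilde\alpha)$.

The arc $\alpha$ cuts off a disk from $\A$. This disk meets $P$: otherwise it would be contained in $U$, and $\alpha$ could be homotoped into $C_0$. It follows that $Q(\widetilde\alpha)$ is nonempty. But $T$ coincides with the translation $\tau^{-k}$ on $\widetilde P$, and a nontrivial translation preserves no nonempty bounded set. So $k=0$.
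\end{proof}

\begin{lemma}
\label{lem:inv}
For every $a\in G$, the subsurface $a(Y)$ is isotopic to $Y$ in $U$.
\end{lemma}

\begin{proof}
Here we view $a$ as a homeomorphism of $U$. It commutes with $f$, so $f'':=af'a^{-1}$ is isotopic to $f'$ in $U$. Choose an essential subsurface $Y_1$ that contains $Y_0\cup a(Y_0)$. Both $f'$ and $f''$ are supported in $Y_1$.

An isotopy of $U$ moves a base point on $C_0$ along $C_0$. Therefore the automorphisms of $\pi_1(U)$ induced by $f'$ and $f''$ agree up to conjugation by a power of the boundary loop $\delta$. Since $\pi_1(Y_1)$ is a subgroup of $\pi_1(U)$ containing $\delta$, the two maps induce the same outer automorphism of $\pi_1(Y_1)$. By the theorem of Baer and Epstein \cite{eps}, their restrictions to $Y_1$ are isotopic.

By Lemma \ref{lem:per}, $Y$ is a pseudo-Anosov piece of $f'|_{Y_1}$, and $a(Y)$ is a pseudo-Anosov piece of $f''|_{Y_1}$. Both contain $C_0$. Since the decomposition into pieces is canonical, they are isotopic.
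\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
The surface $Y$ is a disk with $m\ge2$ holes, with outer boundary $C_0$. Let $H\cong\pi_1(Y)$ be the stabilizer in $\pi_1(U)$ of the component of the preimage of $Y$ that contains $L$. By Artin's theorem \cite[Chapter 1]{birman}, the automorphisms of $H$ induced by homeomorphisms of $Y$ that fix $C_0$ pointwise form a copy of the braid group $\operatorname{Br}_m$. In this group, conjugation by $\delta$ is the full twist or its inverse.

The group $G$ acts on $\widehat U$, and hence on the deck group $\pi_1(U)$ by conjugation. Let $a\in G$. By Lemma \ref{lem:inv}, we can isotope its restriction to $Y$ to a homeomorphism of $Y$. After a further isotopy in a collar of $C_0$, the corresponding lift fixes $L$ pointwise. These isotopies do not change the induced homomorphism $H\to\pi_1(U)$. So $a$ preserves $H$ and acts on it as a braid.

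We obtain a homomorphism $G\to\operatorname{Br}_m$. Composing it with the exponent sum gives a homomorphism $\epsilon\colon G\to\Z$ with $\epsilon(\tau)=\pm m(m-1)\ne0$. On the other hand, \eqref{eq:rel} gives $e\,\epsilon(\tau)=0$. This contradiction proves the proposition, and with it Theorem \ref{thm:ann}.
\end{proof}

\section{Back to closed surfaces}
\label{sec:closed}

We can now prove that the bundles of Section \ref{sec:setup} are not flat.

\subsection{The annular cover}

Fix a hyperbolic metric on a closed orientable surface $\Sigma$, and let $\gamma\subset\Sigma$ be a simple closed geodesic. Let $\tau\in\pi_1(\Sigma)$ be a deck transformation of $\mathbb H^2$ corresponding to $\gamma$. The complement in $\overline{\mathbb H^2}$ of the two fixed points of $\tau$ can be identified with $\At$, smoothly in the interior, so that $\tau$ becomes the unit translation. The interior of $\A$ is then the cover of $\Sigma$ associated to $\langle\tau\rangle$.

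By a theorem of Nielsen \cite[Chapter 3]{cb}, every lift to $\mathbb H^2$ of a homeomorphism of $\Sigma$ extends to a homeomorphism of $\overline{\mathbb H^2}$, and its boundary values stay constant along a lifted isotopy.

If a homeomorphism $\varphi$ of $\Sigma$ preserves the isotopy class of $\gamma$, then some lift of $\varphi$ normalizes $\langle\tau\rangle$. This lift is unique up to powers of $\tau$, because $\langle\tau\rangle$ is its own normalizer in $\pi_1(\Sigma)$. It therefore induces a well-defined homeomorphism $\varphi_\A$ of $\A$, and $\varphi\mapsto\varphi_\A$ is a homomorphism. The map $\varphi_\A$ preserves the orientation if and only if $\varphi$ does. It exchanges $C_0$ and $C_1$ if and only if the isotopy class of $\varphi$ exchanges the sides of $\gamma$.

\begin{lemma}
\label{lem:dehn}
If $\varphi$ is isotopic to the Dehn twist along $\gamma$, then one of $\varphi_\A$ and $\varphi_\A^{-1}$ is a unit twist.
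\end{lemma}

\begin{proof}
The statement only concerns boundary values, so we may assume that $\varphi$ is the standard twist, supported in a collar of $\gamma$. Remove the preimage of this collar from $\mathbb H^2$. Let $X_0$ and $X_1$ be the two components adjacent to the collar of the axis of $\tau$, with $X_j$ on the side of $L_j$. The lift of $\varphi$ which is the identity on $X_0$ coincides with $\tau^{\pm1}$ on $X_1$. Each $X_j$ has a nonabelian stabilizer in $\pi_1(\Sigma)$, so its closure contains ideal points other than the fixed points of $\tau$. These points lie on $L_j$, and they are the fixed points required by Definition \ref{def:twist}.
\end{proof}

\subsection{Non-flat bundles}

The theorem in the introduction is a consequence of the following slightly stronger statement, in which only one element is assumed to be differentiable.

\begin{theorem}
\label{thm:main}
Let $h\ge2$, and let $E_i\to B_i$ be the bundle of Example \ref{ex:one} or of Example \ref{ex:two}. Its monodromy has no realization $\Phi$ such that $\Phi(c)$ is a $C^1$ diffeomorphism. In particular, $E_i$ is not flat.
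\end{theorem}

\begin{proof}
Assume that $\Phi$ exists, and let $\Sigma$ be the fiber over the base point. Since the monodromy preserves $\gamma$, the rule $u\mapsto\Phi(u)_\A$ defines an action of $\pi_1(B_i)$ on $\A$. By Lemmas \ref{lem:mon}(1) and \ref{lem:dehn}, after possibly inverting $c$, the map $z:=\Phi(c)_\A$ is a unit twist. It is a $C^1$ diffeomorphism in the interior. By Lemma \ref{lem:mon}(3), it is symmetric: we are in case \ref{s1} if $i=1$, and in case \ref{s2} if $i=2$.

Let $E_S\to S$ be the pull-back of $E_i$ to $S\times\{0\}$. Let $\Pi$ be the group of pairs $(u,\psi)$, where $u\in\pi_1(S)$ and $\psi$ is a lift of $\Phi(u)$ to $\mathbb H^2$. Both $\Pi$ and $\pi_1(E_S)$ are extensions of $\pi_1(S)$ by $\pi_1(\Sigma)$, with the same outer action. Since $\pi_1(\Sigma)$ has trivial center, they are isomorphic as extensions.

By Lemma \ref{lem:mon}(2), we get a homomorphism $\pi_1(UTS)\to\Pi$ which sends the class of the fiber to $\tau^{\pm1}$. That class is central, so every pair $(u,\psi)$ in the image satisfies $\psi\tau=\tau\psi$. Thus $\psi$ extends to a lift of $\Phi(u)_\A$ to $\At$. It preserves the orientation and commutes with $\tau$, so it preserves $L_0$ and $L_1$. Moreover, $\Phi(u)_\A$ commutes with $z$, because $u$ commutes with $c$. We have obtained a homomorphism $\pi_1(UTS)\to G(z)$ which sends the class of the fiber to $\tau^{\pm1}$.

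The Euler number of $UTS$ is $2-2h$. Hence the $(2h-2)$-th power of the class of the fiber is a product of $h$ commutators in $\pi_1(UTS)$, and so is its inverse. It follows that $\tau^{2h-2}$ is a product of $h$ commutators in $G(z)$. Since $2h-2\ge h$, this contradicts Theorem \ref{thm:ann}.
\end{proof}

\begin{corollary}
\label{cor:dim}
For all $g\ge3$ and $d\ge4$, there is a non-flat oriented $\Sigma_g$-bundle over a closed, oriented, aspherical $d$-manifold.
\end{corollary}

\begin{proof}
Take $h=g-1$. The circle bundle $B_2\to N$ has the section $\theta=0$. Therefore the closed, orientable, aspherical manifold $B_2\times(S^1)^{d-3}$ retracts onto a copy of $B_1=N\times S^1$. Pull back $E_1$ along this retraction. A flat connection on the resulting bundle would restrict to one on $E_1$.
\end{proof}

\begin{remark}
For a fixed fiber, Example \ref{ex:one} gives non-flat bundles over infinitely many $3$-manifolds. Indeed, let $N'\to N$ be a connected finite cover with $N'$ non-orientable, and let $S'$ be the orientation cover of $N'$. The pull-back of $UTS$ to $S'$ is $UTS'$. So the pull-back of $E_1$ to $N'\times S^1$ still satisfies Lemma \ref{lem:mon}, with $S'$ in place of $S$, and the proof of Theorem \ref{thm:main} applies. It does not apply to the pull-back to $S\times S^1$, where the symmetry needed in Proposition \ref{prop:fix} is lost.
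\end{remark}

\end{document}
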